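\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}

\begin{document}

\title{A counterexample to the deformation conjecture for maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a simple homotopy self-equivalence of the presentation complex of $\langle x,t\mid x^4\rangle$ which is not homotopic to a $3$-deformation. Thus Wall's theorem on formal deformations fails in dimension two, and the deformation conjecture (the generalized Andrews--Curtis conjecture) is false in the form which asks that a given simple homotopy equivalence be realized. No subcomplex is held fixed, and new generators may be introduced freely. As an application, in each dimension $\geq 6$ we find a PL manifold with infinitely many $2$-dimensional spines, no two of which are related by a $3$-deformation inside the manifold.
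\end{abstract}

\maketitle

\section{Introduction}

This paper gives an obstruction to realizing a simple homotopy equivalence of $2$-complexes by a $3$-deformation, and applies it to spines of PL manifolds. We first review the conjecture in question, which has two standard forms.

\subsection{Deformations of $2$-complexes}
An \emph{$n$-deformation} is a finite sequence of elementary expansions and collapses \cite[\S4]{Cohen} through finite CW complexes of dimension at most $n$. It determines a homotopy class of simple homotopy equivalences. Wall \cite{Wall} proved that for $n\geq3$ every simple homotopy equivalence between $n$-complexes is homotopic to an $(n+1)$-deformation. The same is true of graphs. For $2$-complexes Wall's theorem gives only a $4$-deformation, and the \emph{deformation conjecture} concerns the missing case.

\smallskip
\noindent\emph{For maps:} every simple homotopy equivalence between finite $2$-complexes is homotopic to a $3$-deformation.

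\noindent\emph{For complexes:} any two simple homotopy equivalent finite $2$-complexes are related by some $3$-deformation.
\smallskip

The first form is the exact analogue of Wall's theorem, and is the generalized Andrews--Curtis conjecture as stated by Bobtcheva and Quinn \cite{BQ}. The second is the form used by Freedman, Krushkal and Lidman \cite{FKL}, who proposed to attack it with exotic $4$-manifolds. See \cite{HM} for a survey. We disprove the first form, using a complex with four cells.

\begin{thm}\label{thm:main}
Let $K$ be the presentation complex of $\langle x,t\mid x^4\rangle$. There is a simple homotopy equivalence $h\colon K\to K$, equal to the identity on the $1$-skeleton, such that no nonzero power of $h$ is homotopic to a $3$-deformation. The same holds for $h\vee\mathrm{id}\colon K\vee Y\to K\vee Y$ whenever $Y$ is a finite connected $2$-complex with $H_2(Y;\mathbb Q)=0$.
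\end{thm}

So Wall's bound of four is sharp, and the $3$-deformations of $K$ to itself form a subgroup of infinite index in its group of simple self-equivalences.

\begin{remark}
The closest earlier results restrict the moves. Barmak \cite{Barmak} found presentations with simple homotopy equivalent complexes which are inequivalent if no generators may be added. Sadofschi Costa \cite{SC} recently disproved the \emph{relative} conjecture, in which a common subcomplex must be left untouched. His subcomplex contains $2$-cells, and his two complexes do $3$-deform to a point once it is allowed to change. Theorem~\ref{thm:main} places no restriction on the deformation.
\end{remark}

\begin{remark}
We do not settle the conjecture for complexes, since the source and target of $h$ are the same. Nor does the obstruction apply to contractible complexes, the setting of the original Andrews--Curtis conjecture.
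\end{remark}

\subsection{Spines}
A subpolyhedron of the interior of a compact PL manifold $M$ is a \emph{spine} if $M$ is a regular neighborhood of it. A $3$-deformation is \emph{inside $M$} if all of its complexes are embedded in $M$, compatibly with the inclusions between them. The existence of $2$-dimensional spines was studied in \cite{FKL}, where it is shown to fail in dimension five. The next result concerns uniqueness, which fails even in the dimensions where the $s$-cobordism theorem holds.

\begin{thm}\label{thm:spines}
Let $d\geq6$ and let $M$ be a regular neighborhood of $K$ in $\mathbb R^d$. Then $M$ has spines $K_n$, $n\in\Z$, each PL homeomorphic to $K$, no two of which are related by a $3$-deformation inside $M$.
\end{thm}

\subsection{The obstruction, and dimension five}
The infinite cyclic cover of $K$ is a row of copies of the complex $\langle x\mid x^4\rangle$. Each copy carries a twisted $2$-cycle for the character $x\mapsto i$ and another for $x\mapsto-1$. The map $h$ adds, to the first cycle of each copy, a multiple of the second cycle of the next copy. We show that a $3$-deformation cannot do this. Given any $2$-complex homotopy equivalent to $K$, attach the $2$-cells of its cover from left to right. In a sense made precise below, the cycle for $-1$ never appears before the cycle for $i$ of the same copy. Stopping when the latter first appears singles out a line in a fixed twisted homology group. This line is preserved by $3$-deformations and is moved by $h$.

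The use of vanishing second homology to constrain a $2$-complex goes back to Howie's tower argument \cite{Howie}, and local systems play a related role in the recent counterexamples to Wall's $D(2)$ problem \cite{OpenAI,Ivanov}. We need a bound on a rank in place of a vanishing statement, and for this we replace towers by constructible sheaves. The idea of passing from coverings to sheaves and exploiting additivity of the Euler characteristic is borrowed from Friedman's proof of the Hanna Neumann conjecture \cite{Friedman}.

When $d=5$ the polyhedra $K_n\subset M$ can still be constructed, and the complement of an open regular neighborhood of $K_n$ is an $s$-cobordism $C_n$ between $4$-manifolds.

\smallskip
{\bf Question.} {\em For $d=5$, are the $s$-cobordisms $C_n$ PL products?}
\smallskip

If they all are, then Theorem~\ref{thm:spines} holds in dimension five. Otherwise there is a nontrivial $s$-cobordism each of whose ends bounds a $5$-manifold with a $2$-dimensional spine.

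\section{On realizing equivalences by $3$-deformations}\label{sec:main}

In this section we deduce Theorem~\ref{thm:main} from Proposition~\ref{prop:key}, which is proved in Section~\ref{sec:sheaves}.

A \emph{character} of a space is a complex local system of rank one and finite order. We write tensor products of characters multiplicatively, and keep the same letter for pullbacks. By $H_2(W;\alpha)$ we mean the homology group which pairs with $H^2(W;\alpha)$. For connected $W$ it is computed from $\C\otimes_{\pi_1W}C_*(\widetilde W)$, where $\pi_1W$ acts on $\C$ through $\alpha$.

\subsection{The equivalence $h$}
Fix $Y$ as in Theorem~\ref{thm:main}, possibly a point, and put $X=K\vee Y$ and $\pi=\pi_1X$. Lift the $2$-cell of $K$ to a cell $D$ of the universal cover with $\partial D=(1+x+x^2+x^3)e$, where $e$ is a lift of the edge $x$. In $\Z\pi$ set
\[
a=(1-x^2)\,t,\qquad b=(1-x)(1+x^2),\qquad u=1+ab .
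\]
Then $abD$ is a cycle, hence an element of $\pi_2X$. Alter the identity map on the $2$-cell of $K$ by this sphere. The result is $h\vee\mathrm{id}$, which we denote simply by $h$. It sends $D$ to $uD$ and fixes the cells not lying over this $2$-cell. Since $ba=0$, we have
\[
\begin{pmatrix}u&0\\0&1\end{pmatrix}
=\begin{pmatrix}1&a\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\b&1\end{pmatrix}
\begin{pmatrix}1&-a\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-b&1\end{pmatrix}.
\]
Thus $u$ is a unit with trivial class in $\mathrm{Wh}(\pi)$, and $h$ is a simple homotopy equivalence.

Let $\widehat X$ be the infinite cyclic cover defined by the map $\pi\to\Z$ which sends $t$ to $1$ and kills $x$ and $\pi_1Y$. We also write $t$ for its deck transformation. The space $\widehat X$ is a line with a copy $E_j\vee Y_j$ of $E\vee Y$ attached at each integer $j$, where $E$ is the complex of $\langle x\mid x^4\rangle$. The group $\pi_1E_j$ is generated by $x_j=t^jxt^{-j}$, and the $2$-cell $D_j$ of $E_j$ is the image of $t^jD$.

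Let $\alpha_j$ be the character of $\widehat X$ which sends $x_j$ to $i$ and is trivial on all other $E_k$ and on every $Y_k$. Put
\[
\gamma=\alpha_0\alpha_1^2 .
\]
We have $H_2(E;\C)=0$, whereas a nontrivial character $\alpha$ of $E$ has $H^1(E;\alpha)=0$ and $H_2(E;\alpha)=\C$. Therefore
\begin{equation}\label{eq:homology}
H_2(\widehat X;\C)=0,\qquad H_2(\widehat X;\alpha_j)=\C D_j,\qquad H_2(\widehat X;\gamma)=\C D_0\oplus\C D_1 .
\end{equation}
Let $\hat h$ be the lift of $h$ which fixes the $1$-skeleton of $\widehat X$. We have $ab=(1-x_0^2)(1-x_1)(1+x_1^2)\,t$, while $\gamma(x_0)=i$ and $\gamma(x_1)=-1$. So in $H_2(\widehat X;\gamma)$,
\begin{equation}\label{eq:action}
\hat h_*D_0=D_0+8D_1,\qquad \hat h_*D_1=D_1 .
\end{equation}

\subsection{Quasi-spherical classes}
Let $Z$ be a compact polyhedron of dimension at most two. A sheaf of finite-dimensional complex vector spaces on $Z$ is \emph{constructible} if it is constant on each open simplex of some PL triangulation; see \cite[\S8.1]{KS}. Let $\alpha$ be a character of $Z$. A class in $H_2(Z;\alpha)=H^2(Z;\alpha)^*$ is \emph{quasi-spherical} if, as a linear functional, it factors through the map
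\[
H^2(Z;\alpha)\longrightarrow H^2(Z;\G)
\]
induced by a morphism $\alpha\to\G$ to a constructible sheaf with $H^1(Z;\G)=0$. Taking direct sums shows that these classes form a subspace $S_\alpha(Z)$, and that a single morphism $\alpha\to\G$ accounts for all of them. For example, if $H^1(Z;\alpha)=0$ then we may take $\G=\alpha$, and every class is quasi-spherical.

\begin{lemma}\label{lem:natural}
Let $f\colon Z\to Z'$ be a map of compact polyhedra of dimension at most two, and $\alpha$ a character of $Z'$. Then $f_*S_\alpha(Z)\subset S_\alpha(Z')$.
\end{lemma}

\begin{proof}
After a homotopy $f$ is PL. A morphism $f^*\alpha\to\G$ has an adjoint $\alpha\to f_*\G$, and $f_*\G$ is constructible. By the Leray spectral sequence, $H^1(Z';f_*\G)$ injects into $H^1(Z;\G)=0$. The composition $H^2(Z';\alpha)\to H^2(Z;f^*\alpha)\to H^2(Z;\G)$ factors through the map $H^2(Z';\alpha)\to H^2(Z';f_*\G)$.
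\end{proof}

For any CW complex $W$, let $S_\alpha(W)\subset H_2(W;\alpha)$ be the span of the subspaces $f_*S_\alpha(Z)$, over all maps $f\colon Z\to W$ from compact polyhedra of dimension at most two. By Lemma~\ref{lem:natural} this extends the first definition. It is natural under all maps, is homotopy invariant, and is the union of the images of $S_\alpha(W')$ over finite subcomplexes $W'$.

The following proposition is the heart of the proof.

\begin{proposition}\label{prop:key}
Let $Z$ be a finite $2$-complex with $H_2(Z;\C)=0$. Let $\alpha,\beta$ be characters such that $H_2(Z;\alpha)$ and $H_2(Z;\beta)$ have dimension at most one. If $S_\alpha(Z)\neq0$ and $S_\beta(Z)=0$, then $\dim S_{\alpha\beta^k}(Z)=1$ for every $k\in\Z$.
\end{proposition}

Note that $H_2(Z;\alpha\beta^k)$ itself may have larger dimension.

\subsection{The line of a marked complex}
A \emph{marking} of a finite complex $L$ is a homotopy equivalence $\mu\colon L\to X$. Pulling back $\widehat X$ gives a cover $\widehat L$ and a homotopy equivalence $\hat\mu\colon\widehat L\to\widehat X$ commuting with $t$. We pull back characters along $\hat\mu$. For a subcomplex $A\subset\widehat L$ we write
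\[
S_\alpha[A]\subset H_2(\widehat X;\alpha)
\]
for the image of $S_\alpha(A)$. These subspaces increase with $A$. Homotopic markings give isomorphic covers with homotopic maps to $\widehat X$, and so give the same subspaces.

Now suppose $\dim L\leq2$. Then $H_2(A;\alpha)$ injects into $H_2(\widehat X;\alpha)$ for every subcomplex $A$ and every $\alpha$. Choose a lift $\hat c$ of each $2$-cell $c$ of $L$. A \emph{half-space} is a subcomplex of the form
\[
A=\widehat L^{(1)}\cup\bigcup_c\ \bigcup_{k\leq n_c}t^k\hat c
\]
for some integers $n_c$. Thus $A\subset tA$. Call $A$ \emph{active} if $S_{\alpha_0}[A]\neq0$, and \emph{critical} if $A$ is active and $t^{-1}A$ is not. Since $t^*\alpha_1\cong\alpha_0$, a half-space is critical exactly when $S_{\alpha_0}[A]\neq0$ and $S_{\alpha_1}[A]=0$.

\begin{lemma}\label{lem:line}
Every half-space has exactly one critical translate. For a critical half-space $A$, the subspace $S_\gamma[A]\subset H_2(\widehat X;\gamma)$ is a line, and it does not depend on $A$.
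\end{lemma}

\begin{proof}
The inclusion $E_0\subset\widehat X$ factors up to homotopy through a map $E_0\to\widehat L$, whose image lies in $t^kA$ for large $k$. The class $D_0$ is quasi-spherical in $E_0$, so these translates are active. On the other hand, by \eqref{eq:homology} the space $H_2(\widehat L;\alpha_0)$ is spanned by one finite cellular cycle. For very negative $k$ the translate $t^kA$ misses a cell in its support, so $H_2(t^kA;\alpha_0)=0$ and $t^kA$ is not active. Activity is preserved under enlargement, and the first claim follows.

Let $A$ be critical. By \eqref{eq:homology}, every finite subcomplex $Z\subset A$ has $H_2(Z;\C)=0$ and $\dim H_2(Z;\alpha_j)\leq1$. It also has $S_{\alpha_1}(Z)=0$, and $S_{\alpha_0}(Z)\neq0$ once $Z$ is large enough. Proposition~\ref{prop:key} shows that $S_\gamma[Z]$ is a line for all such large $Z$. Hence $S_\gamma[A]$ is a line.

Any two half-spaces are joined by a sequence of steps, each adding or removing one $2$-cell. It is therefore enough to compare the critical translates of $A$ and $A'$ when $A\subset A'\subset tA$, and we may assume that $A$ is critical. Then $A'$ is active and $t^{-2}A'\subset t^{-1}A$ is not. So the critical translate of $A'$ is either $A'$, which contains $A$, or $t^{-1}A'$, which is contained in $A$. In both cases one line contains the other, and they are equal.
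\end{proof}

We denote this line by $\Lambda(L,\mu)$.

\subsection{Invariance of the line}

\begin{proposition}\label{prop:invariance}
Let $g\colon L\to L'$ be the homotopy equivalence given by a $3$-deformation between $2$-complexes, and let $\mu$ be a marking of $L'$. Then $\Lambda(L,\mu g)=\Lambda(L',\mu)$.
\end{proposition}

\begin{proof}
Following the idea of Wright \cite{Wright}, we keep track of a $2$-complex throughout the deformation. Call a subcomplex $J$ of dimension at most two a \emph{core} of $P$ if $P$ is obtained from $J$ by a sequence of $3$-dimensional elementary expansions. We write these, in order, as $(f_1,B_1),\dots,(f_r,B_r)$, where $f_l$ is the free face of the $3$-cell $B_l$. A core contains the $1$-skeleton of $P$.

The complexes in the deformation inherit markings compatible with the inclusions, and we mark their cores by restriction. Let $P,P'$ be consecutive complexes and $J$ a core of $P$. We will find a core $J'$ of $P'$ with the same line. This proves the proposition, because a $2$-complex is its own only core.

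\smallskip
\emph{An expansion or collapse of dimension at most two.} The two cells involved are attached along the $1$-skeleton and do not meet the closure of any $3$-cell. So the same move can be made on $J$, and it produces a core $J'$ of $P'$. By symmetry assume $J\subset J'$. If $A'$ is a half-space of $\widehat J'$, then $A=A'\cap\widehat J$ is a half-space of $\widehat J$. The retraction $J'\to J$ sends the new cells into the $1$-skeleton, so its lift sends $A'$ into $A$. This lift commutes up to homotopy with the maps to $\widehat X$. Hence $S_\alpha[A']=S_\alpha[A]$ for all $\alpha$ and all $A'$, and the lines agree.

\smallskip
\emph{An expansion of dimension three.} Take $J'=J$.

\smallskip
\emph{A collapse of dimension three.} Suppose $B_j$ is collapsed through a free face $f$. Then $f$ is disjoint from the closure of $B_l$ for $l\neq j$; in particular $f\neq f_l$ for $l\neq j$. If $f=f_j$, take $J'=J$. Otherwise put $J'=(J\smallsetminus f)\cup f_j$. The pairs $(f_l,B_l)$ with $l\neq j$, in their original order, expand $J'$ to $P'$. So $J'$ is a core of $P'$, and $(f,B_j)$ then expands $P'$ to $P$.

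Choose a lift $\hat B_l$ of each $B_l$. Let $\hat f_l$ be the unique lift of $f_l$ in its boundary, and let $\hat f$ be the unique lift of $f$ in the boundary of $\hat B_j$. Choose lifts of the remaining $2$-cells arbitrarily. Given integers $n_0,n_1,\dots,n_r$, let $Q\subset\widehat P$ consist of the $1$-skeleton and the cells
\begin{align*}
&t^k\hat B_l\ \text{ and }\ t^k\hat f_l &&\text{for } k\leq n_l,\quad 1\leq l\leq r,\\
&t^k\hat f &&\text{for } k\leq n_j,\\
&t^k\hat c &&\text{for } k\leq n_0,\ \text{ where $c$ is any remaining $2$-cell.}
\end{align*}
Apart from $\hat f_l$, and $\hat f$ when $l=j$, the only $2$-cells met by the boundary of $\hat B_l$ are finitely many lifts of the cells $c$ and of the $f_m$ with $m<l$. So $Q$ is a subcomplex if $n_0\gg n_1\gg\dots\gg n_r$.

In each of the two collapses $P\searrow J$ and $P\searrow J'$, the subcomplex $Q$ contains a lift of a $3$-cell exactly when it contains the corresponding lift of the face through which that cell is collapsed. Consequently $Q$ deformation retracts onto each of the half-spaces $A=Q\cap\widehat J$ and $A'=Q\cap\widehat J'$. It follows that
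\[
S_\alpha[t^kA]=S_\alpha[t^kQ]=S_\alpha[t^kA']
\]
for all $\alpha$ and $k$. Thus $t^kA$ and $t^kA'$ are critical for the same $k$, and they give the same line.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Mark $X$ by $h^n$, $n\geq0$. Since $h$ is the identity on the $1$-skeleton, the cover and its characters do not depend on $n$. Let $A$ be a half-space which contains $D_j$ exactly when $j\leq0$. It contains $E_0$, and $H_2(A;\alpha_1)=0$, so it is critical. Also $H_2(A;\gamma)=\C D_0$. By \eqref{eq:action},
\[
\Lambda(X,h^n)=\C\,(D_0+8nD_1).
\]
For $n>0$ this differs from $\Lambda(X,\mathrm{id})=\C D_0$. By Proposition~\ref{prop:invariance}, $h^n$ is not homotopic to a $3$-deformation. Deformations can be reversed, so neither is $h^{-n}$.
\end{proof}

\section{Sheaves on $2$-complexes: proof of Proposition~\ref{prop:key}}\label{sec:sheaves}

Throughout this section $Z$ is a finite simplicial complex of dimension at most two with $H^2(Z;\C)=0$. All sheaves and subsheaves are constructible for this fixed triangulation. They form an abelian category, and the cohomology of $\F$ is computed by a cochain complex which in degree $q$ is the sum of the stalks $\F_\sigma$ over the $q$-simplices $\sigma$. We omit $Z$ from the notation and write $h^q=\dim H^q$ and $\alpha\F=\alpha\otimes\F$. The numbers
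\[
|\F|=\sum_\sigma\dim\F_\sigma,\qquad
\chi(\F)=\sum_\sigma(-1)^{\dim\sigma}\dim\F_\sigma=h^0(\F)-h^1(\F)+h^2(\F)
\]
are additive in short exact sequences, and are unchanged by tensoring with a character.

Call $\F$ \emph{$\alpha$-null} if $H^2(\alpha\F)=0$. Since $H^3=0$, quotients and extensions of $\alpha$-null sheaves are $\alpha$-null. Every $\F$ therefore has a largest $\alpha$-null subsheaf $T_\alpha\F$. Call $\F$ \emph{$\alpha$-free} if $T_\alpha\F=0$. The quotient $\F/T_\alpha\F$ is $\alpha$-free, and so is any subsheaf of an $\alpha$-free sheaf. The trivial character is denoted by $1$.

A global section $s$ of $\F$ is a morphism $\C\to\F$. Its image $\langle s\rangle$ is $1$-null, because $H^2(\C)=0$. Applying this to sections of $\alpha\F$ gives
\begin{equation}\label{eq:free}
\F\text{ is $\alpha$-free}\quad\Longrightarrow\quad H^0(\alpha\F)=0\ \text{ and }\ \chi(\F)=h^2(\alpha\F)-h^1(\alpha\F).
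\end{equation}
A section $s$ of $\F$ induces a map $s_\alpha\colon H^2(\alpha)\to H^2(\alpha\F)$, and by right exactness of $H^2$,
\begin{equation}\label{eq:onto}
\F/\langle s\rangle\text{ is $\alpha$-null}\quad\Longrightarrow\quad s_\alpha\text{ is onto}.
\end{equation}
The \emph{$\alpha$-closure} of $s$ in $\F$ is the preimage $\B\subset\F$ of $T_\alpha(\F/\langle s\rangle)$. Thus $\B/\langle s\rangle$ is $\alpha$-null and $\F/\B$ is $\alpha$-free.

An \emph{$\alpha$-witness} is a sheaf which is $1$-null and $\alpha$-free and has $\chi>0$. Let $m(\alpha)$ be the least value of $|\F|$ over all $\alpha$-witnesses. If there is none, put $m(\alpha)=\infty$ and call $\alpha$ \emph{inert}. The trivial character is inert. Tensoring with $\alpha$ shows that
\begin{equation}\label{eq:size}
\F\text{ is $\alpha$-null and $\beta$-free},\ \chi(\F)>0\quad\Longrightarrow\quad|\F|\geq m(\alpha^{-1}\beta).
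\end{equation}
In particular, if $\alpha^{-1}\beta$ is inert, then an $\alpha$-null and $\beta$-free sheaf has $\chi\leq0$.

\begin{lemma}\label{lem:valuation}
We have $m(\alpha\beta)\geq\min\{m(\alpha),m(\beta)\}$ and $m(\alpha^{-1})=m(\alpha)$. Hence the inert characters form a group, and $m(\alpha\omega)=m(\alpha)$ whenever $\omega$ is inert.
\end{lemma}

\begin{proof}
Let $\F$ be an $\alpha\beta$-witness. The subsheaf $T_\alpha\F$ is $\alpha$-null and $\alpha\beta$-free, and the quotient $\F/T_\alpha\F$ is $1$-null and $\alpha$-free. One of them has $\chi>0$, and \eqref{eq:size} gives the inequality. Characters have finite order, so $\alpha^{-1}$ is a positive power of $\alpha$. This gives $m(\alpha^{-1})\geq m(\alpha)$, and equality follows by symmetry.
\end{proof}

Let $r(\alpha)$ be the largest rank of a map $s_\alpha$, where $s$ is a section of a sheaf $\F$ with $H^1(\alpha\F)=0$. A morphism $\alpha\to\G$ is the same thing as a section of $\alpha^{-1}\G$. So $r(\alpha)\leq\dim S_\alpha(Z)$, with equality after a suitable subdivision of $Z$. The next lemma bounds $r$ from above.

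\begin{lemma}\label{lem:upper}
If $\omega$ is inert, then $r(\alpha\omega)\leq h^2(\alpha)$.
\end{lemma}

\begin{proof}
Put $\delta=\alpha\omega$. Choose $\F$ and $s$ so that $H^1(\delta\F)=0$ and $s_\delta$ has rank $r(\delta)$. Dividing $\F$ by $T_\delta\F$ does not change $H^2(\delta\F)$ and keeps $H^1(\delta\F)$ zero. We may thus assume that $\F$ is $\delta$-free.

Let $\B$ be the $\delta$-closure of $s$ in $\F$. By \eqref{eq:free} we have $H^0(\delta(\F/\B))=0$. Hence $H^1(\delta\B)$ injects into $H^1(\delta\F)=0$. The sheaf $\B$ is $\delta$-free and $s_\delta$ factors through $H^2(\delta\B)$, so
\[
\chi(\B)=h^2(\delta\B)\geq r(\delta).
\]

Next let $\B'$ be the $\alpha$-closure of $s$ in $\B$. The quotient $\B/\B'$ is $\alpha$-free, and it is $\delta$-null because it is a quotient of $\B/\langle s\rangle$. The subsheaf $T_\alpha\B'$ is $\alpha$-null and $\delta$-free. Since $\omega$ and $\omega^{-1}$ are inert, both have $\chi\leq0$. Therefore $\B''=\B'/T_\alpha\B'$ satisfies $\chi(\B'')\geq\chi(\B)$. Finally $\B''$ is $\alpha$-free, so \eqref{eq:free} and \eqref{eq:onto} give
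\[
r(\delta)\leq\chi(\B'')\leq h^2(\alpha\B'')\leq h^2(\alpha\B')\leq h^2(\alpha).\qedhere
\]
\end{proof}

For the lower bound we use \emph{minimal} $\alpha$-witnesses, that is, those with $|\F|=m(\alpha)$.

\begin{lemma}\label{lem:minimal}
A minimal $\alpha$-witness $\F$ has a section $s$ for which $s_\alpha$ is onto.
\end{lemma}

\begin{proof}
Since $H^2(\F)=0$ and $\chi(\F)>0$, there is a nonzero section $s$. Let $\B$ be its $\alpha$-closure. The sheaf $\langle s\rangle$ is $1$-null, so we have a filtration
\[
0\neq\langle s\rangle\subset T_1\B\subset\B\subset\F .
\]
The sheaves $T_1\B$ and $\F/\B$ are $1$-null and $\alpha$-free. The sheaf $\B/T_1\B$ is $1$-free, and it is $\alpha$-null because it is a quotient of $\B/\langle s\rangle$. One of these three has $\chi>0$. By \eqref{eq:size} and Lemma~\ref{lem:valuation}, that one has size at least $m(\alpha)=|\F|$, so the other two vanish. As $T_1\B\neq0$, we conclude that $\B=\F$. Now apply \eqref{eq:onto}.
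\end{proof}

\begin{lemma}\label{lem:lower}
Suppose that $\alpha$ is not inert and $h^2(\alpha)\leq1$. Then $r(\alpha\omega)\geq1$ for every inert $\omega$.
\end{lemma}

\begin{proof}
Put $\delta=\alpha\omega$. Then $m(\delta)=m(\alpha)<\infty$, and we can choose a minimal $\delta$-witness $\F$. The quotient $\F/T_\omega\F$ is $1$-null and $\omega$-free, so it has $\chi\leq0$. Hence $\chi(T_\omega\F)>0$. The sheaf $T_\omega\F$ is $\omega$-null and $\delta$-free, so \eqref{eq:size} gives $|T_\omega\F|\geq m(\alpha)=|\F|$. Thus $\F$ is $\omega$-null, and $\omega\F$ is a minimal $\alpha$-witness.

Lemma~\ref{lem:minimal}, applied to $\omega\F$ and $\alpha$, gives $h^2(\delta\F)\leq h^2(\alpha)\leq1$. By \eqref{eq:free},
\[
0<\chi(\F)=h^2(\delta\F)-h^1(\delta\F),
\]
so $h^2(\delta\F)=1$ and $H^1(\delta\F)=0$. The same lemma, applied to $\F$ and $\delta$, gives a section for which $s_\delta$ is onto. This map has rank one.
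\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Fix $k$. The statement is homotopy invariant, so we may take $Z$ to be simplicial. Subdivide it so that $r=\dim S$ for each of the characters $\alpha$, $\beta$ and $\alpha\beta^k$.

If $\beta$ were not inert, Lemma~\ref{lem:lower} with $\omega=1$ would give $r(\beta)\geq1$. Hence $\beta$ is inert, and so is $\beta^k$ by Lemma~\ref{lem:valuation}. If $\alpha$ were inert, Lemma~\ref{lem:upper} would give $r(\alpha)\leq h^2(\C)=0$. Hence $\alpha$ is not inert. Lemmas~\ref{lem:lower} and~\ref{lem:upper} now give
\[
1\leq r(\alpha\beta^k)\leq h^2(\alpha)\leq1 .\qedhere
\]
\end{proof}

\section{Spines in high dimensions: proof of Theorem~\ref{thm:spines}}

\begin{proof}
Let $\iota\colon K\to M$ be the inclusion. By general position, $\iota h^n$ is homotopic to a PL embedding $\iota_n$ into the interior of $M$. Put $K_n=\iota_n(K)$.

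That $K_n$ is a spine follows from the standard argument recalled in \cite[\S3]{FKL}. Let $N$ be a regular neighborhood of $K_n$ in the interior of $M$, and let $C_n$ be the closure of $M\smallsetminus N$. Both $K$ and $K_n$ have codimension at least three. Hence the inclusions of $\partial N$, $\partial M$ and $C_n$ into $M$ induce isomorphisms on $\pi_1$. By excision in the universal cover and duality, $C_n$ is an $h$-cobordism. Its torsion is that of $\iota_n$, which is zero. For $d\geq6$ the PL $s$-cobordism theorem \cite[Chapter 6]{RS} shows that $C_n$ is a product. So $M$ is a regular neighborhood of $K_n$.

Suppose a $3$-deformation inside $M$ carries $K_m$ to $K_n$. Identifying both with $K$, we obtain a $3$-deformation $g\colon K\to K$ with $\iota_ng\simeq\iota_m$. Since $\iota$ is a homotopy equivalence, $g\simeq h^{m-n}$. Theorem~\ref{thm:main} then forces $m=n$.
\end{proof}

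The $s$-cobordism theorem removes the difficulty which \cite{FKL} found in the existence of spines, but no increase in the ambient dimension removes the one found here. It lies in the $2$-complexes themselves. Changing a $2$-cell by a sphere is a single $3$-deformation when the sphere avoids that cell, and $h$ changes a cell by a sphere which runs over the cell itself.

\end{document}
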